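# $K_0$ of the $K(n)$-local fp spectra via finite subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Grothendieck group of the locally fp $K(n)$-local spectra modulo torsion, at every prime and height. It is infinite cyclic, and the class of $BP\langle n\rangle$ is $m_n$ times a generator, where $m_n$ is the largest order of a finite $p$-subgroup of the Morava stabilizer group. This determines the $K(n)$-local fp side of Levy's Euler pairing. We also show that the Euler characteristic of Hovey and Strickland is not surjective at height $2$ and the prime $2$.

## 1. Introduction

Let $p$ be a prime and $n\geq 1$. A bounded below $p$-complete spectrum $Y$ is *fp of type at most $n$* if $\pi_*(Y\otimes Z)$ is finite for every finite spectrum $Z$ of type at least $n+1$ [MR99]. In his study of the $K$-theory of chromatic layers, Levy [Lev22, §7] attaches to such a $Y$ the Euler characteristic
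$$\chi_Y\colon K_0(\mathrm{Sp}^\omega_{\geq n+1})\to\mathbb Z,\qquad Z\mapsto\sum_t(-1)^t\log_p|\pi_t(Y\otimes Z)|.$$
If the class of $BP\langle n\rangle$ is $d$ times the class of an fp spectrum, then $d$ divides $\chi_{BP\langle n\rangle}$, and small complexes of type $n+1$ cannot exist.

Let $m_n$ be the largest order of a finite $p$-subgroup of the Morava stabilizer group $\mathbb S_n$. By Hewett [Hew95],
$$m_n=\begin{cases}1&\text{if }p-1\nmid n,\\ 8&\text{if }p=2\text{ and }n\equiv2\bmod 4,\\ p^{1+v_p(n)}&\text{otherwise.}\end{cases}$$
Levy asks whether the image of $\chi_{BP\langle n\rangle}$ is $m_n\mathbb Z$, and whether fp spectra account for all of its divisibility [Lev22, Questions 7.4 and 7.5]. He verifies both for $n\leq2$. Carrick and Hill [CH25] show that $BP\langle n\rangle$ is divisible by $m_n$, modulo torsion and up to an odd factor, when $p=2$ and $n\not\equiv2\bmod4$.

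These results exhibit fp spectra smaller than $BP\langle n\rangle$. Here we determine how small such a spectrum can be.

A $K(n)$-local spectrum $Y$ is *locally fp* if $\pi_*(Y\otimes X)$ is degreewise finite for a finite spectrum $X$ of type $n$. Write $\mathcal P_n$ for the category of these. Lee and Pstrągowski [LP24] prove that it is the thick subcategory generated by $\widehat E=L_{K(n)}BP\langle n\rangle$. At height $1$ this is due to Hahn and Mitchell [HM07].

A compact $K(n)$-local spectrum $X$ admits an equivalence $\Sigma^{a|v_n|}X\simeq X$ for some $a>0$. For $Y\in\mathcal P_n$ we put
$$\langle Y,X\rangle=\frac1a\sum_{t=0}^{a|v_n|-1}(-1)^t\log_p|\pi_t(Y\otimes X)|.$$
This is independent of $a$ and additive in $Y$. The two Euler characteristics of Hovey and Strickland [HS99, Problem 16.4] are $\chi(X)=\langle\widehat E,X\rangle$ and $\xi(X)=\langle L_{K(n)}\mathbb S,X\rangle$.

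**Theorem A.** *For all $p$ and $n$ there is a homomorphism $r\colon K_0(\mathcal P_n)\to\mathbb Q$ with $r(\widehat E)=1$ and the following properties.*

1. *The image of $r$ is exactly $\frac1{m_n}\mathbb Z$.*
2. *The kernel of $r$ is killed by a positive integer depending only on $p$ and $n$. It is zero if $p-1\nmid n$.*
3. *$\langle Y,X\rangle=r(Y)\chi(X)$ for every $Y\in\mathcal P_n$ and every compact $K(n)$-local $X$.*

The generator comes from a higher real $K$-theory, so no locally fp spectrum of nonzero rank $r$ improves on these theories. Theorem A also decides when retracts are needed in the theorem of Lee and Pstrągowski.

**Corollary 1.1.** *Every locally fp spectrum is built from $\widehat E$ by finitely many shifts and cofibres if and only if $p-1\nmid n$.*

For connective spectra we obtain the following.

**Theorem B.** *Let $Y$ be fp of type at most $n$, and suppose that $L_{T(n)}Y\to L_{K(n)}Y$ is an equivalence. There is a number $r\in\frac1{m_n}\mathbb Z$ such that*
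$$\chi_Y(Z)=r\,\chi_{BP\langle n\rangle}(Z)$$
*whenever $Z$ is the cofibre of a $v_n$-self map of a type $n$ complex. In particular, if $\chi_{BP\langle n\rangle}=d\,\chi_Y$ for an integer $d$, then $d$ divides $m_n$.*

The hypothesis holds on the thick subcategory generated by $BP\langle n\rangle$ and for the spectra of [CH25]. Mahowald and Rezk conjecture that it always holds [MR99, Conjecture 7.3]. Thus the bound of Carrick and Hill is the best that such fp spectra can give, and when $p-1\nmid n$ they give no obstruction at all.

We do not construct new finite spectra, and so we do not settle Levy's question on the image of $\chi_{BP\langle n\rangle}$. On the compact side of the pairing we prove only the following, which shows that $\chi$ is not always surjective.

**Theorem C.** *For $p=2$, the image of $\chi\colon K_0(\mathrm{Sp}^\omega_{K(2)})\to\mathbb Z$ is $2\mathbb Z$.*

The number $r(Y)$ is the rank of the Morava $E$-cohomology of $Y$ over an Iwasawa algebra. Its denominator visibly divides the index of any uniform open subgroup, and the work lies in replacing this index by $m_n$. For this we need an Iwasawa algebra version of Moody's induction theorem for polycyclic-by-finite groups [Moo89]. Its torsion-free case is classical, see [AB07, FL06]. We prove the case we need in Sections 2 and 3.

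The proof uses Serre's construction of finite-dimensional complexes [Ser71], whose profinite form is developed by Symonds [Sym07]. It also uses Brown's poset of finite subgroups [Bro75], with Quillen's contraction of its fixed points [Qui78]. In Section 4 we pass to spectra, using the finite complex from the proof of the Hopkins–Ravenel smash product theorem.

### Conventions

- Categories are $\infty$-categories, and Verdier quotients are idempotent completed.
- $K$ is nonconnective $K$-theory. For a noetherian ring, $G_0$ is the Grothendieck group of finitely generated modules.
- $k$ is a finite field of characteristic $p$.
- In Sections 2 and 3, $G$ is a $p$-adic analytic pro-$p$ group and $\Lambda_G=k[[G]]$. We write $m(G)$ for the largest order of a finite subgroup of $G$.

## 2. Permutation modules

We use the following standard facts [DDMS99, Bru66].

- $\Lambda_G$ is local and noetherian, and $G$ has finitely many conjugacy classes of finite subgroups.
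- $G$ is a closed subgroup of some $GL_N(\mathbb Z_p)$. There is a lattice $L$ in its Lie algebra, stable under conjugation, such that for large $s$ the group $U_s=G\cap(1+p^sM_N(\mathbb Z_p))$ is uniform and equals $\exp(p^sL)$.
- If $U$ is uniform and $\mathfrak a\subset\Lambda_U$ is the augmentation ideal, then $\mathrm{gr}_{\mathfrak a}\Lambda_U$ is a polynomial ring, generated by the classes of the elements $u-1$. The ring $\Lambda_U$ is a domain of finite global dimension.

Let $D(G)$ be the bounded derived category of finitely generated $\Lambda_G$-modules. It is a full subcategory of the bounded derived category $\widehat D(G)$ of profinite modules. The goal of this section is the following.

**Theorem 2.1.** *The modules $k[[G/F]]$, for $F$ finite, generate $D(G)$ as a thick subcategory.*

We begin with a finiteness statement.

**Lemma 2.2.** *Let $F\subset G$ be finite. Let $U=U_s$ with $s$ large, and let $A\subset\Lambda_U$ be the subring fixed under conjugation by $F$. For every $M\in D(G)$, the graded module $H^*(F;M)$ is noetherian over $H^{\mathrm{ev}}(F;k)\otimes A$.*

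*Proof.* Elements of $A$ commute with $F$, so they act on $H^*(F;M)$ naturally in $M$. Give $A$ the filtration induced by the powers of $\mathfrak a$. We first show that $\mathrm{gr}\,\Lambda_U$ is finite over $\mathrm{gr}\,A$.

Take $s$ with $p^{s-1}>|F|$. For $X,X'\in p^sL$, the elements $\exp(X+X')$ and $\exp(X)\exp(X')$ differ by an element of $U_{2s-1}$. Such an element is a $p^{s-1}$-th power in $U$, so the two are congruent modulo $\mathfrak a^{p^{s-1}}$. For a subset $T\subset F$ put
$$\pi_T(X)=\sum_{S\subset T}(-1)^{|T\setminus S|}\exp\Big(\sum_{\gamma\in S}\gamma X\gamma^{-1}\Big)\in\Lambda_U.$$
Modulo $\mathfrak a^{p^{s-1}}$ this is the product, in any order, of the elements $\exp(\gamma X\gamma^{-1})-1$ for $\gamma\in T$.

Let $x\in\mathfrak a/\mathfrak a^2$ be the class of $\exp(X)-1$. The element $\sum_{|T|=j}\pi_T(X)$ lies in $A\cap\mathfrak a^j$, and its class is the $j$-th elementary symmetric function of the conjugates $\gamma x$. So $x$ is integral over $\mathrm{gr}\,A$. These classes generate $\mathrm{gr}\,\Lambda_U$, which proves the claim. By the Artin–Tate lemma, $\mathrm{gr}\,A$ is noetherian.

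By long exact sequences we may assume that $M$ is a module. Then $\mathrm{gr}_{\mathfrak a}M$ is finite over $\mathrm{gr}\,A$, and $F$ acts on it $\mathrm{gr}\,A$-linearly. By Evens' theorem [Eve61], $H^*(F;\mathrm{gr}\,M)$ is noetherian over $H^{\mathrm{ev}}(F;k)\otimes\mathrm{gr}\,A$.

Filter $H^*(F;M)$ by the images of the groups $H^*(F;\mathfrak a^iM)$. This filtration is complete and separated in each degree, because the modules $M/\mathfrak a^iM$ are finite. Its associated graded is a subquotient of $H^*(F;\mathrm{gr}\,M)$, so it is noetherian. Given a graded submodule, choose finitely many elements whose leading terms generate its associated graded. Since $A$ is complete, successive approximation shows that they generate the submodule. $\square$

Next we resolve $M$ by induced modules that need not be finitely generated. Write $\widehat{\mathrm{Ind}}$ for completed induction, the left adjoint of restriction on $\widehat D$.

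**Lemma 2.3.** *There is an integer $b$ such that every $M\in\widehat D(G)$ has a $b$-step filtration whose layers are finite sums of objects $\widehat{\mathrm{Ind}}_F^GN$, with $F$ finite and $N\in\widehat D(F)$.*

*Proof.* By the projection formula it suffices to treat $M=k$. Choose an open normal uniform subgroup $U$ and a finite resolution $Q_\bullet\to k$ by finitely generated free $\Lambda_U$-modules. The embedding $G\subset U\wr\mathrm{Sym}(G/U)$ makes $Q_\bullet^{\widehat\otimes[G:U]}$ a finite resolution of $k$ by profinite $G$-modules.

The Koszul signs give characters of open subgroups of $G$ with values in $k^\times$, and these are trivial because $G$ is pro-$p$. So each term has the form $k[[X]]$, where $X$ is a second countable profinite $G$-set on which $U$ acts freely. In particular $X$ has finite stabilizers.

Let $X_j\subset X$ be the closed set of points whose stabilizer has order at least $p^j$. Write $X_j\setminus X_{j+1}$ as a countable disjoint union of compact open $G$-stable subsets $Z_i$. Then
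$$k[[X_j]]/k[[X_{j+1}]]=\prod_ik[[Z_i]].$$

Each $Z_i$ is the disjoint union of the sets $G\times_{N_G(F)}Z_i^F$, over the conjugacy classes of subgroups $F$ of order $p^j$. The group $N_G(F)/F$ acts freely on $Z_i^F$, so the quotient map has a continuous section [RZ10, §5.6]. Thus $Z_i\cong\coprod_FG/F\times Z_{i,F}$ for profinite sets $Z_{i,F}$. The displayed quotient is therefore
$$\bigoplus_F\widehat{\mathrm{Ind}}_F^G\prod_ik[[Z_{i,F}]].\qquad\square$$

Call a map in $\widehat D(G)$ a *ghost* if it is zero on $H^*(F;-)$ for every finite $F\subset G$.

**Lemma 2.4.** *Any composite of $b\cdot m(G)^2$ ghosts is zero.*

*Proof.* We use the usual ghost lemma. Suppose that each of $c$ composable maps kills all maps from objects in some class. Then their composite kills all maps from $c$-step extensions of such objects.

Fix a finite subgroup $F$. The powers of the augmentation ideal give every complex of abstract $kF$-modules an $|F|$-step filtration by sums of shifts of $k$. So a composite of $|F|$ ghosts vanishes in the derived category of abstract $kF$-modules. It is then zero on $H_*(F;-)$, so its Pontryagin dual is zero on $H^*(F;-)$.

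The same argument for the duals shows that a composite of $|F|^2$ ghosts vanishes in $\widehat D(F)$. By adjunction, a composite of $m(G)^2$ ghosts kills every map from an object $\widehat{\mathrm{Ind}}_F^GN$. Now apply Lemma 2.3. $\square$

*Proof of Theorem 2.1.* Let $M\in D(G)$. For a representative $F$ of each conjugacy class of finite subgroups, choose finitely many generators of $H^*(F;M)$, as Lemma 2.2 allows. They define a map $T\to M$, where $T$ is a finite sum of shifts of modules $k[[G/F]]$.

Let $M\to M_1$ be its cofibre. On $H^*(F;-)$ this map is linear and kills the generators, so it is a ghost. Repeat the construction with $M_1$, and so on. By Lemma 2.4, the map $M\to M_d$ is zero for large $d$. So $M$ is a retract of its fibre, which is a finite extension of shifts of modules $k[[G/F]]$. $\square$

## 3. Localization sequences and induction

Theorem 2.1 allows retracts, so by itself it does not give generators of $G_0$. The obstruction lies in negative $K$-theory, which we control at the same time.

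**Theorem 3.1.** *The group $G_0(\Lambda_G)$ is generated by the classes of the modules $k[[G/F]]$ with $F$ finite, and $K_i(\Lambda_G)=0$ for $i<0$.*

For a nontrivial finite $p$-group $F$, let $e_F\in H^{\mathrm{ev}}(F;k)$ be the product of the Bocksteins $\beta\lambda$ of the nonzero homomorphisms $\lambda\colon F\to\mathbb F_p$. It restricts to zero on every proper subgroup. The cofibre of $\beta\lambda\colon k\to\Sigma^2k$ is built from two shifts of $k[F/\ker\lambda]$. So the cofibre of $e_F$ is built from modules induced from proper subgroups.

**Lemma 3.2.** *For a profinite $F$-set $X$, the map $H^*(F;k[[X^F]])\to H^*(F;k[[X]])$ is an isomorphism after inverting $e_F$.*

*Proof.* Write $X$ as a limit of finite $F$-sets $X_i$. Then $k[[X]]/k[[X^F]]=\lim_ik[X_i]/k[X_i^F]$. Each term is a sum of modules induced from proper subgroups, so $e_F$ kills its cohomology. Cohomology commutes with this limit. $\square$

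For a closed subgroup $H\subset G$, let $D_j(H)\subset D(H)$ be the thick subcategory generated by the $k[[H/F]]$ with $|F|\leq p^j$. Thus $D_0(H)$ is the category of perfect $\Lambda_H$-modules. By Theorem 2.1, $D_j(H)=D(H)$ once $p^j\geq m(G)$. For $j\geq1$ put $Q_j(H)=D_j(H)/D_{j-1}(H)$.

**Lemma 3.3.** *If $F\subset H$ has order $p^j>1$ and $M\in D_j(H)$, then*
$$\pi_{-*}\mathrm{map}_{Q_j(H)}(k[[H/F]],M)=H^*(F;M)[e_F^{-1}].$$

*Proof.* Inducing $e_F$ to $H$ gives a tower of shifts of $k[[H/F]]$ whose transition maps have cofibres in $D_{j-1}(H)$. Mapping out of the tower and taking the colimit gives the functor $H^*(F;-)[e_F^{-1}]$.

If $|F'|<p^j$, then $H/F'$ has no $F$-fixed points. By Lemma 3.2 this functor therefore vanishes on $D_{j-1}(H)$. The formula for mapping spectra in a Verdier quotient now gives the claim. $\square$

We extend these categories to $G$-sets $X$ with closed stabilizers. Let $\Lambda_X$ be the linear category whose objects are the points of $X$, with $\mathrm{Hom}(x,y)=k[[\{g:gx=y\}]]$. It is functorial in $X$, and it is equivalent to the disjoint union of the rings $\Lambda_{G_x}$ over the orbits.

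Derived extension of scalars takes $k[[G_x/F]]$ to $k[[G_y/F]]$ when $x$ maps to $y$. So we obtain functors $X\mapsto D_j(X)$, $D(X)$ and $Q_j(X)$, each the direct sum of its values on the stabilizers of the orbits. Put
$$S(X)=\mathrm{cofib}\big(K(D_0(X))\to K(D(X))\big).$$
Let $\Delta$ be the nerve of the poset of nontrivial finite subgroups of $G$. It is a simplicial $G$-set with closed stabilizers.

**Proposition 3.4.** *The map $|S(\Delta)|\to S(\mathrm{pt})$ is an equivalence.*

*Proof.* The localization sequences give $S(X)$ a natural finite filtration with layers $K(Q_j(X))$. It suffices to treat one layer.

Let $F\subset G$ have order $p^j$. Then $X^F$ is an $N_G(F)$-set. Let $Q^F(X^F)\subset Q_j(X^F)$ be the thick subcategory generated by the modules induced from the trivial module of $F$. We claim that induction gives a natural equivalence
$$\bigoplus_{(F)}Q^F(X^F)\xrightarrow{\ \sim\ }Q_j(X),$$
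where the sum runs over the conjugacy classes of subgroups of order $p^j$.

Take $X=G/H$. The orbits of $N_G(F)$ on $X^F$ correspond to the $H$-conjugacy classes of subgroups $F'\subset H$ that are conjugate to $F$ in $G$, and the stabilizers are the groups $N_H(F')$. So the functor hits the generators.

By Lemmas 3.2 and 3.3, the maps from $k[[H/F']]$ to $k[[H/F'']]$ in $Q_j(H)$ are
$$H^*\big(F';k[[(H/F'')^{F'}]]\big)[e_{F'}^{-1}].$$
This vanishes unless $F'$ and $F''$ are conjugate in $H$. When $F''=F'$ the fixed set is $N_H(F')/F'$, so the answer agrees with the one for $N_H(F')$. This proves the claim.

Finally, $\Delta^F$ is the nerve of the poset of nontrivial finite subgroups $F'$ normalized by $F$. The inclusions $F'\subset F'F\supset F$ contract it by $N_G(F)$-equivariant simplicial homotopies. The functor $K(Q^F(-))$ preserves coproducts, so $|K(Q^F(\Delta^F))|\to K(Q^F(\mathrm{pt}))$ is an equivalence. $\square$

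*Proof of Theorem 3.1.* The spectrum $K(D(H))$ is connective for every $H$, since negative $K$-groups of noetherian abelian categories vanish [Sch06]. We induct on $m(G)$. If $m(G)=1$, then $D(G)=D_0(G)$ by Theorem 2.1, and the result follows because $\Lambda_G$ is local.

In general, let $H$ be the stabilizer of a chain $F_0\subset\dots\subset F_l$ in $\Delta$. Then $F_0$ is a nontrivial normal subgroup of $H$, so $m(H/F_0)<m(G)$. The kernel of $\Lambda_H\to\Lambda_{H/F_0}$ is nilpotent. Hence the two rings have the same negative $K$-groups, and by dévissage the same $G_0$.

The theorem therefore holds for $H$. It follows that $S(G/H)$ is connective, and that its $\pi_0$ is generated by the classes of the $k[[H/F]]$.

By Proposition 3.4, $S(\mathrm{pt})$ is connective, and $\pi_0S(\mathrm{pt})$ is generated by the images of the classes $[k[[G/F]]]\in G_0(\Lambda_G)$. Consider the exact sequence
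$$K_0(\Lambda_G)\to G_0(\Lambda_G)\to\pi_0S(\mathrm{pt})\to K_{-1}(\Lambda_G)\to0.$$
Its second map is surjective, so $K_{-1}(\Lambda_G)=0$. Since $K_0(\Lambda_G)$ is generated by $\Lambda_G$, we also get the stated generators of $G_0(\Lambda_G)$. For $i\geq2$ we have $K_{-i}(\Lambda_G)=\pi_{1-i}S(\mathrm{pt})=0$. $\square$

Choose an open normal uniform subgroup $U$, and let $\mathcal Q$ be the skew field of fractions of $\Lambda_U$. Define $\mathrm{rk}\colon G_0(\Lambda_G)\to\mathbb Q$ by
$$\mathrm{rk}(M)=\dim_{\mathcal Q}(\mathcal Q\otimes_{\Lambda_U}M)/[G:U].$$
The module $k[[G/F]]$ is free over $\Lambda_U$ of rank $[G:U]/|F|$, so its rank is $1/|F|$. We conclude:

**Corollary 3.5.** *The function $\mathrm{rk}$ takes values in $\frac1{m(G)}\mathbb Z$.*

## 4. The rank of a locally fp spectrum

Let $k=\mathbb F_{p^n}$, and let $E$ be the Lubin–Tate theory of the Honda formal group over $k$. Let $\mathfrak m\subset E_0$ be the maximal ideal. Write $\mathbb G=\mathbb S_n\rtimes\mathrm{Gal}(k/\mathbb F_p)$, and let $P\subset\mathbb S_n$ be the normal Sylow pro-$p$ subgroup. Then $m(P)=m_n$, the index $[\mathbb G:P]$ is $n(p^n-1)$, and $P$ acts trivially on $E_*/\mathfrak m=k[u^{\pm1}]$.

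We use the following facts.

- $E^*E$ is the completed twisted group ring $E^*[[\mathbb G]]$ [Hov04].
- This ring is noetherian, as is the local ring $\mathcal A=E_0[[P]]$ [LP24, §2].
- $\mathcal P_n$ is the thick subcategory generated by $E$, and $E$ is a finite sum of even shifts of $\widehat E$ [LP24, §1]. Counting homotopy groups modulo $\mathfrak m$ shows that there are $n(p^n-1)$ summands.

In particular, $\mathrm{map}(-,E)$ identifies $\mathcal P_n^{\mathrm{op}}$ with the perfect modules over $\mathrm{End}(E)$. Each $E^tY$ is a finitely generated $\mathcal A$-module.

We have $\mathcal A/\mathfrak m\mathcal A=\Lambda_P$. The Koszul complex on generators of $\mathfrak m$ is a finite free resolution of $\Lambda_P$ as a right $\mathcal A$-module. So a finitely generated $\mathcal A$-module $M$ determines an object
$$\overline M=\Lambda_P\otimes^{L}_{\mathcal A}M\in D(P).$$
If $L$ is a finite free $E_0$-module with continuous semilinear $P$-action, then
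$$\overline{L\otimes_{E_0}M}\simeq(L/\mathfrak m)\otimes_k\overline M. \tag{4.1}$$
Indeed, $L\otimes_{E_0}-$ is exact, preserves free $\mathcal A$-modules and commutes with reduction modulo $\mathfrak m$.

**Definition 4.1.** For $Y\in\mathcal P_n$, put $r(Y)=\mathrm{rk}\,\overline{E^0Y}-\mathrm{rk}\,\overline{E^1Y}$.

Apply (4.1) with $L=E_2$. It shows that for any finitely generated graded $E^*E$-module, the rank of the degree $t$ part depends only on the parity of $t$. So $r$ is additive in cofibre sequences. By Corollary 3.5 it defines a homomorphism
$$r\colon K_0(\mathcal P_n)\to\tfrac1{m_n}\mathbb Z.$$
Since $E^0E$ is free over $\mathcal A$ of rank $n(p^n-1)$, we have $r(\widehat E)=1$.

**Lemma 4.2.** *If $E^*Y$ has finite projective dimension over $E^*E$, then $[Y]=r(Y)[\widehat E]$.*

*Proof.* The ring $E^*E$ is complete along the kernel of its map to the twisted group ring of $\mathbb G/P$ over $k[u^{\pm1}]$. The extension $\mathbb F_p[v_n^{\pm1}]\subset k[u^{\pm1}]$ is Galois with group $\mathbb G/P$. So this quotient is a graded matrix ring of size $n(p^n-1)$ over a graded field.

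There is therefore exactly one indecomposable finitely generated graded projective module up to shift, and $E^*E$ is a sum of $n(p^n-1)$ shifts of it. It must be $E^*\widehat E$. So if $E^*Y$ is projective, then $Y$ is a sum of shifts of $\widehat E$.

Otherwise, choose a map from $Y$ to a finite sum of shifts of $E$ that is surjective on $E^*$. The cohomology of its cofibre has smaller projective dimension. By induction $[Y]$ is a multiple of $[\widehat E]$, and applying $r$ identifies the multiple. $\square$

Hopkins and Ravenel construct a nonzero finite $p$-local spectrum $W$, with only even cells, such that $E_0W/\mathfrak m$ is free over $k[C]$ for every subgroup $C\subset\mathbb S_n$ of order $p$ [Rav92, §8.3 and Appendix C]. The elementary abelian subgroups of $\mathbb S_n$ are cyclic. By Chouinard's theorem [Cho76], $E_0W/\mathfrak m$ and its dual are then free over every finite $p$-subgroup.

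Let $w$ be the number of cells of $W$. If $p-1\nmid n$, then $P$ is torsion-free and we take $W$ to be the sphere.

**Proposition 4.3.** *For every $Y\in\mathcal P_n$ we have $w[Y]=w\,r(Y)[\widehat E]$ in $K_0(\mathcal P_n)$.*

*Proof.* We have $[Y\otimes W]=w[Y]$. By Lemma 4.2 it suffices to show that $E^*(Y\otimes W)$ has finite projective dimension over $E^*E$.

Put $L=E^0W$, so that $E^t(Y\otimes W)=L\otimes_{E_0}E^tY$. For finite $F\subset P$, the module $(L/\mathfrak m)\otimes_kk[[P/F]]$ is induced from a free $kF$-module, so it is free. By Theorem 2.1, tensoring with $L/\mathfrak m$ takes all of $D(P)$ to perfect complexes.

By (4.1), the complex $k\otimes^L_{\mathcal A}E^t(Y\otimes W)$ is therefore bounded. Since $\mathcal A$ is local and noetherian, $E^t(Y\otimes W)$ has finite projective dimension over $\mathcal A$. Hence $E^*(Y\otimes W)$ has finite projective dimension over $E^*[[P]]$.

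Finally, every graded $E^*E$-module is a summand of the module induced from its restriction to $E^*[[P]]$. To pass from $P$ to $\mathbb S_n$, we average, since the index is prime to $p$. To pass from $\mathbb S_n$ to $\mathbb G$, choose $c\in W(k)$ of trace $1$ and use the splitting $x\mapsto\sum_\sigma\sigma\otimes c\sigma^{-1}x$, where $\sigma$ runs over the Galois group. $\square$

It remains to realize the denominator $m_n$. The Galois group may have order divisible by $p$, so we have to descend along it as well. Write $\mathbb S_n=\mathcal O_D^\times$, where $D$ is the central division algebra over $\mathbb Q_p$ of invariant $1/n$.

**Lemma 4.4.** *Every finite $p$-subgroup $F\subset\mathbb S_n$ is normalized by a uniformizer of $D$.*

*Proof.* By [Hew95], either $F$ is cyclic, or $p=2$, $n\equiv2\bmod4$ and $F=Q_8$.

If $F$ is cyclic, it generates a totally ramified field. This field lies in a totally ramified extension of $\mathbb Q_p$ of degree $n$, which embeds in $D$. By the Skolem–Noether theorem we may choose the embedding so that its image contains $F$. A uniformizer of that extension is a uniformizer of $D$, and it centralizes $F$.

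If $F=Q_8$, it generates a quaternion algebra $\mathbb H$, and $D=\mathbb H\otimes D'$ with $D'$ of odd degree $n/2$. Normalize the valuation on $D$ so that $v(2)=n$. The element $i+j$ normalizes $F$ and has odd valuation $n/2$. A uniformizer of $D'$ centralizes $F$ and has valuation $2$. A suitable product of these has valuation $1$. $\square$

## 5. The main theorems

We now prove Theorems A and B and Corollary 1.1.

*Proof of Theorem A.* Every class in $K_0(\mathcal P_n)$ is represented by an object. By Proposition 4.3, the kernel of $r$ is killed by $w$, and $K_0(\mathcal P_n)\otimes\mathbb Q$ is spanned by $[\widehat E]$. This proves (2). Both sides of (3) are additive in $Y$ and agree on $\widehat E$, so (3) follows.

For (1), we have shown that the image of $r$ lies in $\frac1{m_n}\mathbb Z$ and contains $1$. We construct $B\in\mathcal P_n$ with $r(B)=(p^n-1)/m_n$. This suffices, because $m_n$ is a power of $p$.

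Choose $F\subset\mathbb S_n$ of order $m_n$ and a uniformizer $\Pi$ normalizing it. There is a form $\Gamma$ of the Honda formal group over $\mathbb F_p$ whose Frobenius endomorphism is $\Pi$ [Haz78, §24]. The Galois action on its automorphisms is conjugation by $\Pi$.

Choose $d$ such that $\Pi^d$ centralizes $F$, and put $k'=\mathbb F_{p^d}$. The group $\widetilde F=F\rtimes\mathrm{Gal}(k'/\mathbb F_p)$ acts on the Lubin–Tate theory $E'=E(k',\Gamma)$ [GH04]. Let $B=(E')^{h\widetilde F}$.

Let $X=\mathbb S/(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$ be a generalized Moore spectrum. Then
$$\chi(X)=\prod_ji_j,\qquad\langle E',X\rangle=d(p^n-1)\chi(X).$$

Each group $E'_tX$ has a finite $F$-stable filtration whose quotients are the trivial module $k'$. So $E'_t(W\otimes X)$ has a finite $F$-stable filtration with quotients $E'_0W/\mathfrak m$. These quotients are free over $k'[F]$, since over $\overline{\mathbb F}_p$ this representation does not depend on the form $\Gamma$.

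Together with Galois descent, this shows that $E'_t(W\otimes X)$ has no higher $\widetilde F$-cohomology. It also shows that the length of its invariants is $1/|\widetilde F|$ times its own length.

Thus $B\otimes W\otimes X$ has degreewise finite homotopy. Since $W\otimes X$ has type $n$, the spectrum $B$ is locally fp, and
$$w\langle B,X\rangle=\langle B\otimes W,X\rangle=\frac{w\,d(p^n-1)\chi(X)}{d\,m_n}.$$
By (3), $r(B)=(p^n-1)/m_n$. $\square$

*Proof of Corollary 1.1.* The stable subcategory generated by $\widehat E$ is dense in $\mathcal P_n$. By Thomason's classification of dense subcategories [Tho97], it consists of the $Y$ with $[Y]\in\mathbb Z[\widehat E]$. By Theorem A, this is all of $\mathcal P_n$ exactly when $m_n=1$. $\square$

*Proof of Theorem B.* Let $X$ have type $n$, and let $v$ be a $v_n$-self map of degree $N=a|v_n|$. The spectrum $Y\otimes X$ is bounded below, and $\pi_*(Y\otimes X/v)$ is finite. So each $\pi_t(Y\otimes X)$ is finite, say of length $\ell_t$, and $v$ is an isomorphism in large degrees.

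By hypothesis, $\pi_t(Y\otimes X)=\pi_t(L_{K(n)}Y\otimes X)$ for large $t$. In particular $L_{K(n)}Y$ is locally fp. For large $T$, the long exact sequence gives
$$\chi_Y(X/v)=\sum_{t\leq T}(-1)^t(\ell_t-\ell_{t-N})=\sum_{T-N<t\leq T}(-1)^t\ell_t=a\,\langle L_{K(n)}Y,X\rangle.$$
By Theorem A this equals $a\,r(L_{K(n)}Y)\chi(X)$. The case $Y=BP\langle n\rangle$ gives $a\chi(X)$, so we may take $r=r(L_{K(n)}Y)$.

For the last claim, evaluate on a generalized Moore spectrum of type $n+1$, where $\chi_{BP\langle n\rangle}$ is nonzero. We get $1/d\in\frac1{m_n}\mathbb Z$. $\square$

**Remark 5.1.** If $Y$ is $K(n)$-locally dualizable, then $\overline{E^tY}$ has finite-dimensional cohomology, so $r(Y)=0$. Theorem A(3) then gives $\xi=0$. This last statement was announced by Burklund and Levy [Lev22, §7].

**Remark 5.2.** Burklund and Levy have also announced that $K_0(\mathrm{Sp}^\omega_{\geq n+1})\otimes\mathbb Q$ is spanned by a generalized Moore spectrum [Lev22, §1]. Granting this, the formula in Theorem B holds for every $Z$. If $\chi_Y$ is surjective for some $Y$ as in Theorem B, then $m_n$ lies in the image of $\chi_{BP\langle n\rangle}$. So a positive answer to Levy's Question 7.5 by such a $Y$ would give the existence half of his Question 7.4. Nothing else in this paper uses the announced result.

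**Question 5.3.** Is $K_0(\mathcal P_n)$ torsion-free when $p-1$ divides $n$?

## 6. Compact spectra at height 2

Levy uses $ko$ to show that finite type $2$ spectra have even Euler characteristic at the prime $2$ [Lev22, §7]. That argument does not apply directly to a compact $K(2)$-local spectrum, which is known only to be a retract of the localization of a finite one. We get around this by first extending scalars to $\mathrm{tmf}$. In this section $p=2$, and all rings are $2$-complete.

*Proof of Theorem C.* The Davis–Mahowald complex $\mathbb S/(2,\eta,v_1)$ has $\chi=2$, so it suffices to show that $\chi$ is always even.

Lawson and Naumann [LN14] construct a commutative square of $\mathbb E_\infty$-rings
$$\begin{array}{ccc}\mathrm{tmf}&\to&ko\\ \downarrow&&\downarrow\\ \mathrm{tmf}_1(3)&\to&ku.\end{array}$$
Here $\mathrm{tmf}_1(3)$ is a form of $BP\langle2\rangle$ with homotopy ring $\mathbb Z_2[a_1,a_3]$, and the lower map identifies $ku$ with $\mathrm{tmf}_1(3)/a_3$.

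Let $\mathcal C_i$ be the thick subcategory of $\mathrm{tmf}$-modules generated by $\mathrm{tmf}\otimes Z$ for $Z$ of type $i$. The tensor product of $\mathrm{tmf}$ with a suitable finite type $0$ complex is $\mathrm{tmf}_1(3)$ [Mat16]. Hence $L_2^f\mathrm{tmf}=L_2\mathrm{tmf}$, and $\mathcal C_2/\mathcal C_3$ is the category of compact $K(2)$-local $\mathrm{tmf}$-modules.

There is a type $3$ complex $Z$ with $\mathrm{tmf}\otimes Z\simeq\mathbb F_2$, having one cell in degree $0$ and the rest in positive degrees [BE20]. The endomorphism ring of this generator of $\mathcal C_3$ is coconnective, with $\pi_0=\mathbb F_2$. The dévissage theorem of [BL23], in the form stated in [Lev22, Theorem 2.1], gives $K(\mathcal C_3)\simeq K(\mathbb F_2)$. So $K_{-1}(\mathcal C_3)=0$, and $K_0(\mathcal C_2)\to K_0(\mathcal C_2/\mathcal C_3)$ is surjective.

For $M\in\mathcal C_2/\mathcal C_3$, put
$$\varphi(M)=\sum_{t=0}^5(-1)^t\log_2\big|\pi_t(\mathrm{tmf}_1(3)\otimes_{\mathrm{tmf}}M)\big|.$$
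This is additive, since $a_3$ has degree $6$ and acts invertibly. Evaluating on a generalized Moore spectrum shows that $r(L_{K(2)}\mathrm{tmf}_1(3))=1$. By Theorem A(3), $\varphi(\mathrm{tmf}\otimes X)=\chi(X)$ for every compact $K(2)$-local $X$.

It remains to show that $\varphi$ is even on the image of each $M_0\in\mathcal C_2$. As in the proof of Theorem B, its value is the Euler characteristic of the homotopy groups of
$$(\mathrm{tmf}_1(3)/a_3)\otimes_{\mathrm{tmf}}M_0\simeq ku\otimes_{\mathrm{tmf}}M_0\simeq C\eta\otimes(ko\otimes_{\mathrm{tmf}}M_0).$$
The spectrum $ko\otimes_{\mathrm{tmf}}M_0$ has finite total homotopy, and $C\eta$ has two cells, both of even degree. So this Euler characteristic is even. $\square$

**Question 6.1.** Is the image of $\chi\colon K_0(\mathrm{Sp}^\omega_{K(n+1)})\to\mathbb Z$ equal to $m_n\mathbb Z$ for all $p$ and $n$?

## References

[AB07] K. Ardakov and K. A. Brown, *Primeness, semiprimeness and localisation in Iwasawa algebras*, Trans. Amer. Math. Soc. 359 (2007).

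[BE20] P. Bhattacharya and P. Egger, *A class of 2-local finite spectra which admit a $v_2^1$-self-map*, Adv. Math. 360 (2020).

[BL23] R. Burklund and I. Levy, *On the K-theory of regular coconnective algebras*, Selecta Math. 29 (2023).

[Bro75] K. S. Brown, *Euler characteristics of groups: the p-fractional part*, Invent. Math. 29 (1975).

[Bru66] A. Brumer, *Pseudocompact algebras, profinite groups and class formations*, J. Algebra 4 (1966).

[CH25] C. Carrick and M. A. Hill, *On higher real K-theories and finite spectra*, arXiv:2507.07051.

[Cho76] L. G. Chouinard, *Projectivity and relative projectivity over group rings*, J. Pure Appl. Algebra 7 (1976).

[DDMS99] J. Dixon, M. du Sautoy, A. Mann and D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge, 1999.

[Eve61] L. Evens, *The cohomology ring of a finite group*, Trans. Amer. Math. Soc. 101 (1961).

[FL06] D. Farkas and P. Linnell, *Congruence subgroups and the Atiyah conjecture*, arXiv:math/0511747.

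[GH04] P. Goerss and M. Hopkins, *Moduli spaces of commutative ring spectra*, in Structured ring spectra, Cambridge, 2004.

[Haz78] M. Hazewinkel, *Formal groups and applications*, Academic Press, 1978.

[Hew95] T. Hewett, *Finite subgroups of division algebras over local fields*, J. Algebra 173 (1995).

[HM07] R. Hahn and S. Mitchell, *Iwasawa theory for K(1)-local spectra*, Trans. Amer. Math. Soc. 359 (2007).

[Hov04] M. Hovey, *Operations and co-operations in Morava E-theory*, Homology Homotopy Appl. 6 (2004).

[HS99] M. Hovey and N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).

[Lev22] I. Levy, *The algebraic K-theory of the K(1)-local sphere via TC*, arXiv:2209.05314.

[LN14] T. Lawson and N. Naumann, *Strictly commutative realizations of diagrams over the Steenrod algebra and topological modular forms at the prime 2*, Int. Math. Res. Not. (2014).

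[LP24] D. J. Lee and P. Pstrągowski, *The monochromatic Hahn–Wilson conjecture*, arXiv:2410.08029.

[Mat16] A. Mathew, *The homology of tmf*, Homology Homotopy Appl. 18 (2016).

[Moo89] J. A. Moody, *Brauer induction for $G_0$ of certain infinite groups*, J. Algebra 122 (1989).

[MR99] M. Mahowald and C. Rezk, *Brown–Comenetz duality and the Adams spectral sequence*, Amer. J. Math. 121 (1999).

[Qui78] D. Quillen, *Homotopy properties of the poset of nontrivial p-subgroups of a group*, Adv. Math. 28 (1978).

[Rav92] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Stud. 128, 1992.

[RZ10] L. Ribes and P. Zalesskii, *Profinite groups*, 2nd ed., Springer, 2010.

[Sch06] M. Schlichting, *Negative K-theory of derived categories*, Math. Z. 253 (2006).

[Ser71] J.-P. Serre, *Cohomologie des groupes discrets*, Ann. of Math. Stud. 70, 1971.

[Sym07] P. Symonds, *Permutation complexes for profinite groups*, Comment. Math. Helv. 82 (2007).

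[Tho97] R. W. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).
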